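\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\vt}{\vartheta}

\begin{document}

\title{Energy Minimising Yang-Mills Connections with Fractal Singular Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Yang-Mills connections whose singular set is the product of a Euclidean space with an arbitrary closed set, for smooth metrics close to the flat one. We use an ansatz of spherical symmetry in the fibres of a rank-$d$ vector bundle, with a scale that varies over the base. For $d\geq5$ the connections are stationary, and for $d\geq10$ they minimise the energy. Thus the singular set of a minimiser need not be stratified, and its Hausdorff dimension need not be an integer.
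\end{abstract}

\section{Introduction}

On a manifold of dimension $N>4$, limits of smooth Yang-Mills connections and minimisers of the Yang-Mills energy can have singularities that no gauge transformation removes. Their regularity theory was developed by Nakajima, Tian, and Tao and Tian \cite{N,Ti,TT}. The singular set of a stationary admissible connection has zero $(N-4)$-dimensional measure, and it is expected to have codimension at least five.

Less is known about the shape of this set. Minimisers in dimension five have isolated singularities \cite{PR}, and these do occur \cite{P}. The singular Hermitian Yang-Mills connections of Bando and Siu \cite{BS} are singular along analytic subvarieties. For recent examples of singular stationary connections, see \cite{HLW}.

Here we consider the following question. \emph{Must the singular set of an energy minimising connection on a smooth Riemannian manifold be stratified by submanifolds, or at least have integer dimension?} For the area functional, Almgren conjectured that the answer is no, and this was proved by Liu \cite{L}. Simon \cite{Si} showed that stable minimal hypersurfaces can be singular along arbitrary closed subsets of a plane. To our knowledge the question has been open for connections, even for stationary ones. We answer it in the negative.

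Our starting point is the method used by Clarke \cite{C} to construct instantons on the manifolds of Bryant and Salamon. Following the model of \cite{BPST}, he multiplies an invariant $1$-form on the total space of a vector bundle by a function of the fibre radius. The field equation becomes an ordinary differential equation, whose constant of integration measures the size of the solution in the fibres. We let this size vary over the base, and vanish on a prescribed closed set.

Let $B^d\subseteq\R^d$ be the open unit ball and let
\[
X=B^d\times\R^d\times\R^m,\qquad N=2d+m,
\]
with coordinates $(x,z,y)$ and flat metric $g_0$. Put $r=|x|$, $n=x/r$ and $X_0=\{r=0\}$. We consider the $\so(d)$-valued form
\begin{equation}\label{eqn:ansatz}
A=(f-1)\,(dn\,n^T-n\,dn^T)+\varphi\,(dz\,n^T-n\,dz^T),
\end{equation}
where $f$ and $\varphi$ are functions of $(r,y)$.

\begin{thm}\label{thm:stationary}
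Let $d\geq5$ and $m\geq1$, and let $K\subseteq\R^m$ be any closed set. There is a smooth metric $g$ on $X$, as close to $g_0$ as we wish in any given $C^k$ norm, and a stationary Yang-Mills connection $A$ for $g$, of the form (\ref{eqn:ansatz}), whose singular set is exactly
\[
\Sigma=\{0\}\times\R^d\times K.
\]
Moreover, there are metrics $g_j$ converging smoothly to $g$, and non-singular Yang-Mills connections $A_j$ for $g_j$, such that $A_j\to A$ smoothly away from $X_0$ and $F_{A_j}\to F_A$ in $L^2_{loc}(X)$.
\end{thm}

This result is proved in Section \ref{sec:limit}, using the construction of Section \ref{sec:scale}.

\begin{thm}\label{thm:minimising}
If $d\geq10$, the connection $A$ in Theorem \ref{thm:stationary} can be chosen to be energy minimising.
\end{thm}

This is proved in Section \ref{sec:min}. The competitors are not required to have any symmetry. They may have other singularities, and may live on other bundles. Since $\dim_H\Sigma=d+\dim_HK$, taking $d=10$ and $d=5$ gives the following.

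\begin{cor}
For $N\geq21$, every real number in $[10,N-10]$ is the Hausdorff dimension of the singular set of an energy minimising connection on a smooth Riemannian $N$-manifold. For $N\geq11$, the same holds for stationary connections and every real number in $[5,N-5]$.
\end{cor}

The plan of modulating a smoothing of a cone, and then correcting the metric, is due to Simon \cite{Si}. It does not carry over directly. The singular model here is $f=\varphi=0$, and it is Yang-Mills for every metric with the relevant symmetry, so changing the metric exerts no force on it. We overcome this with the second term of (\ref{eqn:ansatz}), which couples $f$ to an off-diagonal coefficient of the metric.

The ansatz with $\varphi=0$ is classical, and the special role of $d=10$ is known from the study of its flows \cite{Bi,BW}. Our proof of minimality is modelled on the use of Hardy's inequality by J\"ager and Kaul \cite{JK} for the equator map. A radial gauge makes it available for connections.

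The method has limitations. We have not removed the factor $\R^d$ from $\Sigma$, and we do not treat lower dimensions, real analytic metrics, or instantons for a calibration.

\section{Gauge theory with singularities}\label{sec:defs}

We fix the inner product $\langle a,b\rangle=\frac12\mathrm{tr}(a^Tb)$ on $\so(d)$. The energy density of a connection is $|F_A|^2=\sum_{i<j}|F_{ij}|^2$, computed in an orthonormal frame.

Following \cite{Ti}, we work with connections of locally finite energy that are smooth outside a closed set of locally finite $\cH^{N-4}$ measure. The \emph{singular set} consists of the points across which the bundle and connection have no smooth extension. A point near which $|F_A|$ is unbounded is singular.

\begin{defn}
Such a connection is a \emph{stationary Yang-Mills connection} if $d_A^*F_A=0$ away from its singular set, and the tensor
\[
\sum_k\langle F_{ik},F_{jk}\rangle-\tfrac12|F_A|^2g_{ij}
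\]
is divergence free in the sense of distributions.
\end{defn}

Smooth Yang-Mills connections are stationary.

\begin{defn}\label{defn:min}
A connection $A$ on $X$ with singular set $\Sigma$ is \emph{energy minimising} if
\[
\int_Q|F_A|^2\,dvol_g\leq\int_Q|F_{A'}|^2\,dvol_g
\]
whenever $Q\subseteq X$ is compact, $S\subseteq Q$ is closed with $\cH^{N-4}(S)<\infty$, and $A'$ is a smooth connection on an $SO(d)$-bundle over $X\setminus(S\cup\Sigma)$ that coincides with $A$ outside $Q$.
\end{defn}

\begin{remark}\label{rem:regular}
We will use the following standard fact. A Lipschitz connection form that solves the Yang-Mills equation weakly, for a smooth metric, is locally gauge equivalent to a smooth one. This follows from the existence of Coulomb gauges \cite{U} and elliptic regularity.
\end{remark}

\section{The spherically symmetric ansatz}\label{sec:ansatz}

On $X\setminus X_0$ define
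\[
\nu=n^Tdz,\qquad e=dn,\qquad e'=dz-n\nu.
\]
The forms $e$ and $e'$ take values in $T=n^\perp$. If $e_i,e_i'$ are their components in an orthonormal basis of $T$, then $re_i$, $e'_i$, $dr$, $\nu$, $dy_k$ form an orthonormal coframe for $g_0$.

\begin{lemma}\label{lem:curv}
Put $\beta=fe+\varphi e'$ and $\zeta=(df+\varphi\nu)\wedge e+d\varphi\wedge e'$. The curvature of (\ref{eqn:ansatz}) is
\[
F_A=e\wedge e^T-\beta\wedge\beta^T+\zeta n^T-n\zeta^T.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the connection with $f=\varphi=0$. It preserves the splitting $T\oplus\R n$, and on $T$ it is pulled back from the Levi-Civita connection of $S^{d-1}$. Thus $F_\Gamma=e\wedge e^T$ and $d_\Gamma e=0$. Projecting $de'=-e\wedge\nu-n\,d\nu$ to $T$ gives $d_\Gamma e'=\nu\wedge e$, so $d_\Gamma\beta=\zeta$. The formula follows from $A=\Gamma+\beta n^T-n\beta^T$ and $\beta^T\wedge\beta=0$.
\end{proof}

We next describe the metrics. Let $p,q$ be functions of $(r,y)$ with $D=1+q-p^2>0$. Let $\hat g$ be the metric in which the coframe above has the same inner products as for $g_0$, except that
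\[
\langle dr,\nu\rangle=p,\qquad|\nu|^2=1+q.
\]
Set
\begin{equation}\label{eqn:metric}
g=D^{1/(N-4)}\hat g.
\end{equation}
Since $dvol_{\hat g}=D^{-1/2}dvol_{g_0}$, we have $|F|^2_g\,dvol_g=|F|^2_{\hat g}\,dvol_{g_0}$ for every $2$-form $F$. A conformal change is used in a similar way in \cite{Ka}.

From now on we write $\varphi=e^h$ and $\vt=r\partial_r$, and we put
\begin{align*}
E_1(f,h)&=\vt^2f+(d-4)\vt f+r^2\Delta_yf+(d-2)f\big(1-f^2-r^2\varphi^2\big),\\
E_2(f,h)&=\vt^2h+(\vt h)^2+(d-2)\vt h+r^2\big(\Delta_yh+|\nabla_yh|^2\big)\\
&\qquad-1-(d-2)\big(f^2+r^2\varphi^2\big).
\end{align*}

\begin{prop}\label{prop:equations}
The connection (\ref{eqn:ansatz}) is Yang-Mills on $X\setminus X_0$ for the metric (\ref{eqn:metric}) if
\begin{equation}\label{eqn:system}
E_1=-r^{5-d}\,\partial_r\big(r^{d-3}p\varphi\big),\qquad E_2=q+p\,\varphi^{-1}\partial_rf.
\end{equation}
\end{prop}

\begin{proof}
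The group $O(d)\ltimes\R^d$ acts by $(x,z,y)\mapsto(Rx,Rz+b,y)$, and on the fibre by $R$. It preserves $g$ and $A$. The stabiliser of a point with $r>0$ is $O(T)$. Under it, $\so(d)=\Lambda^2T\oplus T$, and the tangent space is the sum of two copies of $T$ and a trivial representation. Hence the invariant $\so(d)$-valued $1$-forms are exactly the variations of $f$ and $\varphi$ in (\ref{eqn:ansatz}).

The form $d_A^*F_A$ is invariant. It therefore vanishes if the energy per unit volume in $z$ is critical for compactly supported variations of $f$ and $\varphi$. By Lemma \ref{lem:curv},
\begin{align*}
\frac{|F_A|^2_{\hat g}}{d-1}={}&\frac{|\nabla f|^2+2p\varphi\,\partial_rf+(1+q)\varphi^2}{r^2}+|\nabla\varphi|^2\\
&+\frac{d-2}{2}\Big(\frac{(1-f^2)^2}{r^4}+\frac{2f^2\varphi^2}{r^2}+\varphi^4\Big),
\end{align*}
where $\nabla$ is the flat gradient in $(r,y)$. We integrate against $r^{d-1}dr\,dy$. The Euler-Lagrange equations, multiplied by $r^2$ and $r^2/\varphi$ respectively, are (\ref{eqn:system}).
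\end{proof}

For any $f$ and $h$, the system (\ref{eqn:system}) can be solved for $p$ and $q$ by one integration. The problem is to choose $f$ and $h$ so that the resulting metric is smooth along $X_0$.

We build them from solutions of three ordinary differential equations. In terms of a variable $\rho>0$, for which $\vt$ means $\rho\partial_\rho$, put
\[
\kappa=\tfrac14,\qquad\mu=\frac{\rho}{1+\rho},\qquad\omega=(1+\rho)^{-\kappa}.
\]
Let $\gamma\in(0,1)$ be the positive root of $\gamma^2+(d-2)\gamma=1$.

\begin{lemma}\label{lem:profiles}
Let $d\geq5$. In the following statements, each $O(\cdot)$ bound also holds for all $\vt$-derivatives.
\begin{enumerate}
\item There is a solution $U(\rho)$ of
\[
\vt^2U+(d-4)\vt U+(d-2)U(1-U^2)=0
\]
with $|U|<1$, $U=O(\omega)$ and $U-1=O(\mu^2)$.
\item There is a solution $G(\rho)$ of the Riccati equation
\[
\vt G+G^2+(d-2)G=1+(d-2)U^2
\]
with $\gamma\leq G\leq1$, $G-\gamma=O(\omega)$ and $G-1=O(\mu^2)$.
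\item For small $\varepsilon>0$ there is a solution $h_*(r)$, on $0<r\leq1$, of
\[
\vt^2h_*+(\vt h_*)^2+(d-2)\vt h_*=1+(d-2)r^2e^{2h_*}
\]
with $h_*=\log\varepsilon+\gamma\log r+O(\varepsilon^2r^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the variable $\log\rho$ the equation is autonomous. The point $U=1$ is a saddle with exponents $2$ and $2-d$, and we take the branch of its unstable manifold with $U<1$. The function
\[
H=\tfrac12(\vt U)^2-\tfrac{d-2}{4}(1-U^2)^2
\]
satisfies $\vt H=-(d-4)(\vt U)^2$. Hence $H<0$, which gives $|U|<1$, and the orbit converges to the equilibrium $U=0$. The exponents there solve $\lambda^2+(d-4)\lambda+d-2=0$, and have real part at most $-\frac12$.

(2) Since $U^2\leq1$, the interval $[\gamma,1]$ is forward invariant. We take a limit of solutions with $G(\rho_k)=1$ and $\rho_k\to0$. The bounds follow by integrating
\begin{align*}
\vt(G-\gamma)+(G+\gamma+d-2)(G-\gamma)&=(d-2)U^2,\\
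\vt(G-1)+(G+d-1)(G-1)&=(d-2)(U^2-1).
\end{align*}

(3) Write $h_*=\log\varepsilon+\gamma\log r+\psi(\xi)$ with $\xi=\varepsilon^2r^{2+2\gamma}$. Then $\vt=(2+2\gamma)\xi\partial_\xi$, and the equation becomes
\[
(\vt+2\gamma+d-2)\,\vt\psi=(d-2)\xi e^{2\psi}-(\vt\psi)^2.
\]
The operators $\vt^{-1}$ and $(\vt+2\gamma+d-2)^{-1}$ are bounded on absolutely convergent power series in $\xi$ without constant term. On a small disc, the contraction principle applied to $\vt\psi$ gives an analytic solution with $\psi(0)=0$.
\end{proof}

We also define $\ell(\rho)=-\int_\rho^\infty(G-\gamma)\,d\rho/\rho$. Then $\vt\ell=G-\gamma$, the function $e^\ell$ is comparable to $\mu^{1-\gamma}$, and $1-e^{2\ell}=O(\omega)$.

\section{Connections of variable scale}\label{sec:scale}

Fix $\varepsilon$ as in Lemma \ref{lem:profiles}. Let $\cC$ be a family of smooth functions $c:\R^m\to(0,1]$ that satisfy
\begin{equation}\label{eqn:tame}
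|\partial^\alpha c|\leq C_{\alpha,\eta}\,c^{1-\eta}\qquad\text{for all $\alpha$ and all $\eta\in(0,1)$},
\end{equation}
with constants that are the same for the whole family. In this section all constants may depend on $d$, $m$, $\varepsilon$ and $\cC$, but not on $c\in\cC$. We set $\rho=r/c(y)$, so that $\mu$ and $\omega$ become functions of $(r,y)$.

\begin{defn}
For a positive weight $W$, we write $v=\cO(W)$ if
\[
|\vt^j\partial_y^\alpha v|\leq C_{j,\alpha,\eta}\,c^{-\eta}\,W\qquad\text{on }0<r<1,
\]
for all $j$, $\alpha$ and $\eta\in(0,1)$. We denote by $\cS_a$ the set of pairs $(u,v)$ with $u=\cO(r^a\mu^2\omega)$ and $v=\cO(r^a\omega)$.
\end{defn}

These bounds are preserved by $\vt$ and $\partial_y$, and they multiply in the obvious way. By (\ref{eqn:tame}), $\partial_y\log c=\cO(1)$. Since $r^\kappa\omega\leq c^\kappa$,
\begin{equation}\label{eqn:trade}
v=\cO(r^a\omega)\quad\Longrightarrow\quad|\vt^j\partial_y^\alpha v|\leq C\,r^{a-\kappa}c^{\kappa/2}.
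\end{equation}
In particular, if $v=\cO(r^a\omega)$ with $a\geq2$, then $v$ is bounded, $e^{\pm v}=\cO(1)$ and $e^{2v}-1=\cO(r^a\omega)$.

Our first approximation is
\[
f_0=U(\rho),\qquad h_0=h_*(r)+\ell(\rho).
\]
Put $\theta=\vt h_*-\gamma=\cO(r^2)$, so that $\vt h_0=G+\theta$. We have
\[
f_0=\cO(\omega),\qquad\partial_yf_0=\cO(\mu^2\omega),\qquad\partial_yh_0=\cO(\omega).
\]
The function $e^{h_0}$ is comparable to $\varepsilon r^\gamma\mu^{1-\gamma}=\varepsilon\mu(r+c)^\gamma$, with constants depending only on $d$. Therefore
\begin{equation}\label{eqn:phibounds}
e^{h_0}=\cO(\mu),\qquad e^{-h_0}=\cO(r^{-1}).
\end{equation}
We write $E=(E_1,E_2)$ and $w_0=(f_0,h_0)$.

\begin{lemma}\label{lem:first}
$E(w_0)\in\cS_2$.
\end{lemma}

\begin{proof}
The three equations of Lemma \ref{lem:profiles} give
\begin{align*}
E_1(w_0)&=r^2\Delta_yf_0-(d-2)r^2f_0e^{2h_0},\\
E_2(w_0)&=2(G-\gamma)\theta+(d-2)r^2e^{2h_*}(1-e^{2\ell})+r^2\big(\Delta_yh_0+|\nabla_yh_0|^2\big).
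\end{align*}
Each term satisfies the required bound by the estimates above.
\end{proof}

The leading part of the linearisation of $E$ at $w_0$ is $L=(L_1,L_2)$, where
\begin{align*}
L_1(u,v)&=\vt^2u+(d-4)\vt u+(d-2)(1-3U^2)u,\\
L_2(u,v)&=\vt^2v+(2G+d-2)\vt v-2(d-2)Uu.
\end{align*}
It maps $\cS_a$ to itself.

\begin{lemma}\label{lem:linear}
For $a\geq2$ and $(k_1,k_2)\in\cS_a$, there is $(u,v)\in\cS_a$ with $L(u,v)=(k_1,k_2)$.
\end{lemma}

\begin{proof}
We use the coordinates $s=\log\rho$ and $y$, in which the coefficients of $L$ do not depend on $y$. The derivatives $\partial_y$ at fixed $\rho$ and at fixed $r$ differ by $(\partial_y\log c)\vt$. Either can therefore be used in the definition of $\cO$. Since $\vt\log(r^a\omega)\geq a-\kappa\geq1$, we have, for fixed $y$,
\begin{equation}\label{eqn:integral}
\int_{-\infty}^sr^a\omega\,ds'\leq r^a\omega.
\end{equation}

The coefficients of $L_1$ converge exponentially as $s\to\pm\infty$. The limiting exponents are $2$ and $2-d$ at $-\infty$, and have negative real part at $+\infty$. By Gronwall's inequality, the propagator for $(u,\vt u)$ from $s'$ to $s\geq s'$ has norm at most $C\mu(s)^2/\mu(s')^2$.

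Define $u$ by Duhamel's formula, integrating from $s'=-\infty$. Then (\ref{eqn:integral}) gives
\[
|u|+|\vt u|\leq Cc^{-\eta}r^a\mu^2\omega.
\]
Derivatives in $y$ at fixed $s$ commute with the formula, and higher derivatives in $s$ are obtained from the equation. So $u=\cO(r^a\mu^2\omega)$.

The second equation is of first order for $\vt v$, with positive coefficient $2G+d-2$ and source $k_2+2(d-2)Uu=\cO(r^a\omega)$. Its propagator is at most $1$. Integrating twice from $-\infty$ and using (\ref{eqn:integral}), we obtain $v=\cO(r^a\omega)$ in the same way.
\end{proof}

\begin{lemma}\label{lem:nonlinear}
If $w\in\cS_2$ and $w'\in\cS_a$ with $a\geq2$, then
\[
E(w_0+w+w')-E(w_0+w)-Lw'\in\cS_{a+2}.
\]
\end{lemma}

\begin{proof}
Write $w=(u,v)$, $w'=(u',v')$ and $(f,h)=w_0+w$. The first component is
\begin{align*}
r^2\Delta_yu'&-(d-2)\big[(f+u')^3-f^3-3f_0^2u'\big]\\
&-(d-2)r^2e^{2h}\big[u'e^{2v'}+f(e^{2v'}-1)\big].
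\end{align*}
The first bracket is $u'\cdot\cO(r^2)$. The second is $\cO(r^a\omega)$, and $r^2e^{2h}=\cO(r^2\mu^2)$ by (\ref{eqn:phibounds}). So this component is $\cO(r^{a+2}\mu^2\omega)$.

The second component is
\begin{align*}
(2\theta+2\vt v+\vt v')\vt v'&+r^2\big(\Delta_yv'+2\nabla_yh\cdot\nabla_yv'+|\nabla_yv'|^2\big)\\
&-(d-2)\big[(2u+u')u'+r^2e^{2h}(e^{2v'}-1)\big],
\end{align*}
and each term is $\cO(r^{a+2}\omega)$.
\end{proof}

\begin{prop}\label{prop:solution}
For each $c\in\cC$ there is a smooth solution $(f,h,p,q)$ of (\ref{eqn:system}) on $0<r<1$ such that $(f-f_0,h-h_0)\in\cS_2$ and
\begin{equation}\label{eqn:flat}
|\vt^j\partial_y^\alpha p|+|\vt^j\partial_y^\alpha q|\leq C_{a,j,\alpha}\,r^ac^{\kappa/2}\qquad\text{for all }a,j,\alpha.
\end{equation}
\end{prop}

\begin{proof}
By Lemmas \ref{lem:first}, \ref{lem:linear} and \ref{lem:nonlinear}, we can solve
\[
Lw_k=-E(w_0+\dots+w_{k-1})
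\]
inductively, with $w_k\in\cS_{2k}$ and $E(w_0+\dots+w_k)\in\cS_{2k+2}$.

We sum these terms as in Borel's lemma. Let $\chi$ be a smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Choose $r_k\to0$, independent of $c$, so small that $\chi(r/r_k)w_k$ satisfies the inequalities defining $\cS_{2k-1}$ with constant $2^{-k}$, for $j+|\alpha|\leq k$ and $\eta=1/(k+1)$. The sum
\[
w=\sum_{k\geq1}\chi(r/r_k)w_k
\]
is locally finite on $r>0$. Each $(1-\chi(r/r_k))w_k$ lies in every $\cS_a$. Hence $w-(w_1+\dots+w_J)\in\cS_{2J+2}$ for every $J\geq0$.

Put $(f,h)=w_0+w$. By Lemma \ref{lem:nonlinear}, $E(f,h)\in\cS_a$ for every $a$. Now define
\[
p=-e^{-h}r^{3-d}\int_0^rt^{d-5}E_1(t,y)\,dt,\qquad q=E_2-p\,e^{-h}\partial_rf.
\]
Then (\ref{eqn:system}) holds. Both $e^{-h}$ and $\partial_rf$ are $\cO(r^{-1})$, and $E_1,E_2=\cO(r^ac^\kappa)$ for every $a$. This gives (\ref{eqn:flat}).
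\end{proof}

\section{Behaviour as the scale tends to zero}\label{sec:limit}

In this section we prove Theorem \ref{thm:stationary}. Let $\sigma:\R^m\to[0,1]$ be a smooth function with zero set $K$ and with bounded derivatives of all orders. It can be obtained as a rapidly convergent sum of bump functions. Put $c_K=e^{-1/\sigma}$, extended by zero on $K$. Then
\[
|\partial^\alpha c_K|\leq C_\alpha\sigma^{-2|\alpha|}c_K\leq C_{\alpha,\eta}c_K^{1-\eta}.
\]
It follows that the functions
\[
c=\delta(c_K+\tau),\qquad0<\delta\leq\tfrac12,\quad0<\tau\leq1,
\]
form a family $\cC$ satisfying (\ref{eqn:tame}). We apply Proposition \ref{prop:solution} to this family.

By (\ref{eqn:flat}), $p$ and $q$ vanish to infinite order along $X_0$, uniformly in $c$. For small $\delta$ we have $D>0$, and (\ref{eqn:metric}) extends to a smooth metric on $X$ with
\begin{equation}\label{eqn:close}
\|g-g_0\|_{C^k(X)}\leq C_k\,\delta^{\kappa/2}\qquad\text{for every }k.
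\end{equation}

\begin{lemma}\label{lem:shape}
There is a constant $C_0$, depending only on $d$, with the following property. If $\delta$ is sufficiently small in terms of $\varepsilon$, then for all $\tau$,
\begin{equation}\label{eqn:shape}
F_A=\lambda\,e\wedge e^T+dr\wedge\Theta+R,
\end{equation}
where $0\leq\lambda\leq1$, $|\Theta|\leq C_0r^{-2}$ and $|R|\leq C_0\varepsilon r^{-2}$.
\end{lemma}

\begin{proof}
In Lemma \ref{lem:curv}, take $\lambda=1-f_0^2$ and $\Theta=\partial_rf\,(en^T-ne^T)$. By (\ref{eqn:trade}), the quantities
\[
|f-f_0|,\quad|h-h_0|,\quad|\vt(f-f_0)|,\quad|\vt(h-h_0)|,\quad r|\nabla_yf|,\quad r|\nabla_yh|
\]
are at most $C\delta^{\kappa/2}$, and so are at most $\varepsilon$ when $\delta$ is small. Then $\vt f$, $\vt h$ and $\varphi/\varepsilon$ are bounded in terms of $d$ alone. This bounds $\Theta$. The remaining terms of $r^2F_A$ are bounded by a multiple of
\[
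|f-f_0|+r|\nabla_yf|+\varphi\big(1+|\vt h|+r|\nabla_yh|+\varphi\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stationary}]
Fix a small $\delta$, and suppose first that $\tau>0$. The connection is Yang-Mills on $X\setminus X_0$ by Proposition \ref{prop:equations}. We have
\begin{equation}\label{eqn:axis}
f-1=\cO(\mu^2),\qquad\varphi=\cO(\mu).
\end{equation}
Where $c$ is bounded below, these say that $f-1=O(r^2)$ and $\varphi=O(r)$, together with their $\vt$ and $y$ derivatives. Thus the form (\ref{eqn:ansatz}) is Lipschitz across $X_0$. Its curvature is bounded and $X_0$ has codimension $d\geq5$, so it is a weak solution on $X$. By Remark \ref{rem:regular}, it has no singular points.

Now let $\tau\to0$. By (\ref{eqn:trade}), $f$ and $h$ are bounded in $C^\infty_{loc}(\{r>0\})$, uniformly in $\tau$. The metrics are bounded in $C^\infty$ by (\ref{eqn:close}). We pass to a convergent subsequence $(g_j,A_j)\to(g,A)$. The limit satisfies (\ref{eqn:close}) and the Yang-Mills equation on $X\setminus X_0$. It also satisfies Lemma \ref{lem:shape}, since $f_0$ converges pointwise.

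We have $|F_{A_j}|\leq Cr^{-2}$, and $r^{-4}$ is locally integrable because $d\geq5$. By dominated convergence, $F_{A_j}\to F_A$ in $L^2_{loc}(X)$. Each $A_j$ is stationary for $g_j$, so $A$ is stationary for $g$.

It remains to find the singular set. Near a point $y\notin K$ the functions $c$ are bounded below independently of $\tau$. The bounds (\ref{eqn:axis}) then pass to the limit, and $A$ is regular there by the argument above.

If $y\in K$, then $c(y)\to0$. Both $f_0$ and $f-f_0$ tend to zero there, so the limit has $f(r,y)=0$ for all $r$. The $e_i\wedge e_j$ components in Lemma \ref{lem:curv} now give
\[
|F_A|^2_{g_0}\geq\tfrac12(d-1)(d-2)\,r^{-4}.
\]
Hence every point of $\{0\}\times\R^d\times K$ is singular.
\end{proof}

\section{The minimising property}\label{sec:min}

In this section we prove Theorem \ref{thm:minimising}. We first estimate the curvature term in the variation of the energy.

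\begin{lemma}\label{lem:algebra}
In the flat metric, every $\so(d)$-valued $1$-form $b$ satisfies
\[
2\langle e\wedge e^T,b\wedge b\rangle\geq-(d-2)\frac{|b|^2}{r^2}.
\]
\end{lemma}

\begin{proof}
Choose an orthonormal basis of $\R^d$ whose last vector is $n$. For $i\leq d-1$, let $B_i$ be the value of $b$ on the $i$th basis vector, regarded as a tangent vector in the $x$ factor. With $i,j\leq d-1$ and $l\leq d$,
\begin{align*}
2r^2\langle e\wedge e^T,b\wedge b\rangle&=\sum_{i\neq j}[B_i,B_j]_{ij}\\
&=-\sum_l\sum_{i\neq j}(B_i)_{il}(B_j)_{jl}+\sum_l\sum_{i\neq j}(B_i)_{jl}(B_j)_{il}.
\end{align*}
The first double sum is at most $(d-2)\sum_{i,l}(B_i)_{il}^2$. In the second, only terms with $i,j,l$ distinct survive, so its absolute value is at most the sum of $(B_i)_{jl}^2$ over such triples.

Recall that $|B_i|^2=\sum_{j<l}(B_i)_{jl}^2$. The first bound counts each entry of $B_i$ that involves the index $i$, with weight $d-2$. The second counts each of the other entries at most twice. Since $d-2\geq2$, the result follows.
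\end{proof}

\begin{prop}\label{prop:min}
Let $d\geq10$ and $C_0>0$. There is $\varepsilon_0>0$ with the following property. Let $g$ be a smooth metric on $X$ with $|g-g_0|\leq\varepsilon_0$. Let $A$ be a Yang-Mills connection form on $X\setminus X_0$, with no $dr$ component, whose curvature has the form (\ref{eqn:shape}) with
\[
0\leq\lambda\leq1,\qquad|\Theta|\leq C_0r^{-2},\qquad|R|\leq\varepsilon_0r^{-2}.
\]
Then $A$ is energy minimising.
\end{prop}

\begin{proof}
Let $A'$, $Q$ and $S$ be as in Definition \ref{defn:min}. We may assume that $A'$ has finite energy on $Q$. Write $F=F_A$ and $F'=F_{A'}$, and choose $r_0<1$ and a compact set $Q'$ such that $Q\subseteq\{r\leq r_0,\ (z,y)\in Q'\}$.

We first fix the gauge. Let
\[
Z=X_0\cup\{(tx,z,y):(x,z,y)\in S,\ 0\leq t\leq1\}.
\]
This set is closed. Its second part is a Lipschitz image of $S\times[0,1]$, so $\cH^{N-2}(Z)=0$. From any point outside $Z$, the outward radial segment avoids $S\cup X_0$. Radial parallel transport from $\{r>r_0\}$ therefore trivialises the bundle of $A'$ over $X\setminus Z$. In this gauge $A'=A+b$, where $b$ has no $dr$ component and vanishes unless $r\leq r_0$ and $(z,y)\in Q'$.

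Since neither $A$ nor $b$ has a $dr$ component, the radial part of
\[
F'-F=d_Ab+b\wedge b
\]
is linear in $b$. Its coefficients are the $r$-derivatives of the coefficients of $b$ in the coframe $e_i,dz,dy$. For $a>1$ and $\psi$ vanishing near $r=1$, Hardy's inequality states that
\[
\int_0^1|\partial_r\psi|^2r^a\,dr\geq\frac{(a-1)^2}{4}\int_0^1|\psi|^2r^{a-2}\,dr.
\]
No condition at $r=0$ is needed, since the boundary term there has a favourable sign. We apply this on almost every ray, with $a=d-3$ for the coefficients of the $e_i$ and $a=d-1$ for the others. In the flat metric this gives
\begin{equation}\label{eqn:hardy}
\int|F'-F|^2\geq\frac{(d-4)^2}{4}\int\frac{|b|^2}{r^2}.
\end{equation}
In particular, $b/r\in L^2$.

We next show that
\begin{equation}\label{eqn:firstvar}
\int\langle F,d_Ab\rangle_g\,dvol_g=0.
\end{equation}
The integrand equals $\langle F,F'-F-b\wedge b\rangle_g$, which is integrable because $|F|\leq Cr^{-2}$. If $\chi$ is a Lipschitz cut-off function vanishing near $Z$, the Yang-Mills equation gives
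\[
\Big|\int\chi\langle F,d_Ab\rangle_g\,dvol_g\Big|=\Big|\int\langle F,d\chi\wedge b\rangle_g\,dvol_g\Big|\leq C\,\|b/r\|_{L^2}\,\|d\chi/r\|_{L^2},
\]
where the last norm is taken over the support of $b$.

Take $\chi=\chi_1\chi_2$. The factor $\chi_1$ vanishes for $r\leq t$ and equals $1$ for $r\geq2t$, so that $\|d\chi_1/r\|^2_{L^2}\leq Ct^{d-4}$. A compact set of zero $\cH^{N-2}$ measure has zero $W^{1,2}$ capacity \cite[\S4.7]{EG}. For fixed $t$ we can therefore choose $0\leq\chi_2\leq1$, vanishing near $Z$ on the support of $b$, with $\chi_2\to1$ almost everywhere and $\|d\chi_2\|_{L^2}\to0$. Taking this limit and then letting $t\to0$ proves (\ref{eqn:firstvar}).

It follows that
\[
\int_Q\big(|F'|_g^2-|F|_g^2\big)\,dvol_g=\int\big(|F'-F|_g^2+2\langle F,b\wedge b\rangle_g\big)\,dvol_g.
\]
In the flat metric, $dr\wedge\Theta$ is orthogonal to $b\wedge b$. The term $R$, and the difference between $g$ and $g_0$, change the second integrand by at most $C\varepsilon_0|b|^2/r^2$. By (\ref{eqn:hardy}) and Lemma \ref{lem:algebra}, the right-hand side is at least
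\[
\Big(\frac{(d-4)^2}{4}-(d-2)-C\varepsilon_0\Big)\int\frac{|b|^2}{r^2}\,dvol_{g_0},
\]
where $C$ depends only on $d$, $m$ and $C_0$. For $d\geq10$ we have $(d-4)^2/4-(d-2)\geq1$, so this is non-negative when $\varepsilon_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimising}]
Take $C_0$ from Lemma \ref{lem:shape} and $\varepsilon_0$ from Proposition \ref{prop:min}. Choose $\varepsilon$ with $C_0\varepsilon\leq\varepsilon_0$. Then choose $\delta$ so small that Lemma \ref{lem:shape} applies and (\ref{eqn:close}) gives $|g-g_0|\leq\varepsilon_0$. The form (\ref{eqn:ansatz}) has no $dr$ component, so Proposition \ref{prop:min} applies to the connection $A$ of Section \ref{sec:limit}.
\end{proof}

\begin{remark}
The bound $d\geq10$ is sharp for the singular model $\Gamma$. Proposition \ref{prop:min} shows that $\Gamma$ is minimising for the flat metric when $d\geq10$. Its second variation in the direction of a function $f(r)$ is a positive multiple of
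\[
\int\Big((\partial_rf)^2-\frac{d-2}{r^2}f^2\Big)r^{d-3}\,dr.
\]
The constant in Hardy's inequality is sharp, so this takes negative values when $5\leq d\leq9$.
\end{remark}

\end{document}
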